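\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\occ}{\mathrm{occ}}

\title{Isolated solutions of equations over free groups:\\ a B\'ezout inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a system of equations over a free group in which the unknowns occur $n$ times has at most $2^{n^{O(1)}}$ isolated solutions, whatever its coefficients. This gives an explicit, singly exponential form of the uniform bound on rigid solutions that enters the solution of Tarski's problem. Exponential growth is unavoidable. We also use an equation $w(a,b,x,y)=u$ to show that the first order theory of a nonabelian free group is not elementary recursive.
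\end{abstract}

\section{Introduction}

B\'ezout's inequality bounds the number of isolated solutions of a polynomial system in terms of the degrees alone. Over a free group $F$, the work of Makanin and Razborov \cite{Mak,Raz} describes the solutions of every finite system, but it does not say how many there are.

Direct finiteness arguments tend to depend on the coefficients. Touikan \cite{Tou} proves that $w(x,y)=u$ has finitely many minimal solutions of rank two, when $w$ is neither primitive nor a proper power, by bounding certain Nielsen reduced generators in terms of $|u|$. For one unknown, the descriptions in \cite{BGM,FJ} have size polynomial in the length of the equation, coefficients included. In a free monoid such a dependence is real, since $xy=u$ has $|u|+1$ solutions. It is a deep theorem of Sela \cite{Sel3}, and of Kharlampovich and Myasnikov \cite{KM}, that over $F$ the number of rigid solutions of a system with parameters is bounded independently of the parameters. This is a principal ingredient in their work on Tarski's problem. Sela argues by contradiction with limits of actions on trees, and in \cite{KM} the bound is found by an algorithm. We know of no explicit estimate in the literature.

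In this paper we prove that a system in which the unknowns occur $n$ times has at most $2^{n^{O(1)}}$ isolated solutions (see Theorem \ref{thm:main}). The bound depends neither on the coefficients nor on the rank of $F$. It applies in particular to finite solution sets and to rigid solutions.

The proof uses no limit groups or $\R$-trees. Our tool is that any solution can be deformed to a short one (Proposition \ref{prop:short}). From this we deduce that every letter of an isolated solution is copied from a coefficient in boundedly many steps (Proposition \ref{prop:anchor}). We then compare two isolated solutions whose lengths are close, and obtain two gap principles that lead to the count. The idea that nearby solutions either agree or create periodicity is already present in \cite{Sel3}. In the last section we show that, in contrast, the full first order theory of $F$ admits no elementary bound (see Theorem \ref{thm:tower}).

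\subsection{Algebraic Geometry over $F$}

Fix a nonabelian free group $F$ with a finite basis. We identify its elements with reduced words and with the vertices of its Cayley tree. A \emph{system} $S$ is a finite set of equations $E=1$ with $E\in F*F(x_1,\ldots,x_r)$, in which every unknown occurs. Its \emph{size} is the total number of letters $x_i^{\pm1}$, and its \emph{height} is the greatest length of a coefficient. Its solutions $h$ form the variety $V(S)\subset F^r$.

Varieties are the closed sets of a Noetherian topology on $F^r$, and each is defined by finitely many equations \cite{BMR}. \emph{Word maps}, that is, maps given by words with coefficients, are continuous.

\begin{definition}
Two solutions are \emph{equivalent} if they lie in the same connected component of $V(S)$. A solution is \emph{isolated} if it is equivalent to no other, or, what is the same, if it lies in no infinite irreducible subvariety of $V(S)$.
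\end{definition}

An equation in one unknown that holds for infinitely many powers of $g$ holds for all of them \cite{Bau}. So cyclic subgroups are connected, and hence so are $F$ and $F^r$. We will often use the following consequence of continuity:
\begin{equation}\label{eq:const}
\parbox{0.85\textwidth}{if $\pi:V(T)\to V(S)$ is a word map and $\pi(z)$ is isolated, then $\pi(z')=\pi(z)$ for every $z'$ equivalent to $z$.}
\end{equation}

\subsection{Moderate Numbers and Linear Algebra}

\begin{convention}
Throughout, $n\ge2$ bounds the size of $S$. A number is \emph{moderate} if it is at most $2^{n^{O(1)}}$, with an absolute implied constant. The letter $M$ denotes a moderate number depending only on $n$, which may change from one occurrence to the next. A product of $n^{O(1)}$ moderate numbers is moderate.
\end{convention}

A \emph{form} is a linear form on $\R^m$ with integer coefficients. Its \emph{norm} is the sum of their absolute values. On $\R^m$ we use the sup norm.

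\begin{lemma}\label{lem:la}
Consider forms of norm at most $H\geq 2$. There is $D=(mH)^{O(m)}$ such that the following hold for all $v\in\R^m$.
\begin{itemize}
\item[(i)] If $|f(v)|\le\eta$ for all $f$ in some family, then the family vanishes at some $v'\in\Z^m$ with $\|v-v'\|\le D(\eta+1)$.
\item[(ii)] The nonzero numbers $|f(v)|$ lie in at most $m$ intervals $[t,Dt]$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), take a maximal independent subfamily and a nonzero maximal minor. Round the coordinates of $v$ outside this minor to multiples of its determinant, and solve for the others by Cramer's rule. For (ii), choose $f_1,\ldots,f_m$ in turn, with $|f_i(v)|$ least among the forms outside the span of the earlier ones. If $f$ first lies in the span at stage $i$, then $|f_i(v)|\le|f(v)|\le D|f_i(v)|$, again by Cramer's rule.
\end{proof}

\subsection{Rows and Bands}

Introducing unknowns for partial products, we can make $S$ \emph{triangular}: every equation is $s_1s_2s_3=1$, where each $s_i$ is a coefficient, an unknown or the inverse of an unknown. The size remains $O(n)$, the height is unchanged, and the variety changes by an invertible word map.

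Let $h$ be a solution of a triangular system. Write down one \emph{row}, spelling $h(x)$, for each unknown $x$, and one \emph{constant row} for each occurrence of a coefficient. \emph{Letters} and \emph{segments} are occurrences in rows, and \emph{points} are the endpoints of letters. For each equation there are unique factorizations without cancellation
\[h(s_1)=\alpha\beta^{-1},\qquad h(s_2)=\beta\gamma^{-1},\qquad h(s_3)=\gamma\alpha^{-1}.\]
Each of $\alpha,\beta,\gamma$ gives a \emph{band}: a pair of oriented segments, its \emph{bases}, that spell the same word. The endpoints of rows and bases are the \emph{cuts}.

A \emph{move} carries a point or segment of a base to the corresponding place in the other base. A \emph{chain} is a sequence of moves. No nonempty reduced word equals its inverse, so all chains between two given segments induce the same map.

A \emph{relabelling} assigns an element of $F$ to each letter, inverted when the letter is read backwards. We require that the two bases of each band have the same product, and that each constant row keeps its product. Taking products along rows is a word map from the variety of relabellings to $V(S)$.

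Let $\xi(h)\in\Z^m$, with $m=O(n)$, list the lengths of the rows and bands. The position of a cut after $s$ moves is given by a form in $\xi(h)$ of norm $O(s+1)$. The \emph{distance} between solutions $h,h'$ is $\delta=\|\xi(h)-\xi(h')\|$. The length of a band is half a signed sum of three row lengths, so
\begin{equation}\label{eq:dist}
\delta/2\le\max_x\bigl||h(x)|-|h'(x)|\bigr|\le\delta .
\end{equation}

\section{The isolated solutions of a system $S$}

\subsection{Easy Cases}

\begin{lemma}\label{lem:one}
A consistent system of equations of the forms $x=\gamma$ and $x=\alpha x^{\pm1}\beta$, in one unknown $x$, is equivalent to at most two of them. Its variety is $F$, a coset of a maximal cyclic subgroup, or a point.
\end{lemma}
\begin{proof}
Each equation defines such a set, since centralizers of nontrivial elements are maximal cyclic and square roots are unique. Two distinct such cosets meet in at most one point.
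\end{proof}

Write $(A|B)$ for the length of the longest common prefix of $A$ and $B$.

\begin{lemma}\label{lem:cancel}
Given $A,B\in F$ and $\lambda>0$, there are two numbers such that, for $|z|\le\lambda$, every value $(A|zB)>20\lambda$ is within $20\lambda$ of one of them.
\end{lemma}
\begin{proof}
Otherwise there are $z_1,z_2,z_3$ with values $20\lambda<c_1<c_2<c_3$ and $c_2-c_1>20\lambda$. For $i=1,2$ we have $(z_iB|z_3B)=c_i$. So $g_i=z_3^{-1}z_i\ne1$ has length at most $2\lambda$, and $(g_iB|B)$ is within $\lambda$ of $c_i$. Hence the geodesic $[1,B]$ joins the axis of $g_i$ within distance $2\lambda$ of $1$, and leaves it at a distance within $3\lambda$ of $c_i$. The two axes overlap in more than the sum of the translation lengths, so they coincide. Thus $c_2-c_1\le6\lambda$, a contradiction.
\end{proof}

Much better bounds are known for the shortest solution of a quadratic equation \cite{LM,KV}, but we need to stay in a given component.

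\begin{lemma}\label{lem:quad}
If $S$ has height $N$ and each unknown occurs exactly twice, then every solution is equivalent to one with $|h(x)|\le MN$ for all $x$.
\end{lemma}
\begin{proof}
Eliminate the unknowns shared by two equations and apply the cut and paste normalization of surfaces. This reduces us to a single equation
\[\prod[x_i,y_i]\prod_{j=1}^r z_jc_jz_j^{-1}\,c_0=1\quad\text{or}\quad\prod x_i^2\prod_{j=1}^r z_jc_jz_j^{-1}\,c_0=1 .\]
It takes $n^{O(1)}$ substitutions of words of length $O(n)$, so the change of unknowns and its inverse have moderate length.

The unknowns are now a standard system of paths on a compact surface $\Sigma$, with a base point on each boundary component. A solution is a map from $\Sigma$ to the rose of $F$ that spells $c_0,\ldots,c_r$ on the boundary. The powers of a Dehn twist about $\gamma$ insert powers of conjugates of $h(\gamma)$, so Dehn twists preserve equivalence classes.

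The preimage of the midpoints of the petals may be taken to consist of two-sided closed curves and a system $\mathcal A$ of $O(nN)$ disjoint arcs. The letter carried by a closed curve can be replaced by any element of $F$. So, up to equivalence, there are no closed curves. The value of a path then has length at most its number of crossings with $\mathcal A$.

In each boundary component, collapse an interval containing the base point and all endpoints of $\mathcal A$. Extend the image of $\mathcal A$ to a filling arc system, and extract $O(n)$ arcs that cut $\Sigma$ into one polygon. Undoing the collapse, we get paths between base points that cross $\mathcal A$ only near the boundary, hence $O(nN)$ times. Normalizing the polygon gives a standard system of paths, each crossing $\mathcal A$ at most $MN$ times. Some homeomorphism $\varphi$ fixing the boundary takes the old standard system to the new one, so $h\circ\varphi$ has the required length.

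Dehn twists generate the mapping class group of $\Sigma$, unless $\Sigma$ is nonorientable of genus at least two. In that case they generate a subgroup of index two, whose other coset contains a crosscap slide $Y$. (See \cite{Lic1,Lic2,Stu}. The case with boundary follows from the closed case by the Birman exact sequence.) We can take $Y$ to be a fixed substitution in $x_1,x_2$. So one of $h\circ\varphi$ and $h\circ\varphi\circ Y$ is equivalent to $h$.
\end{proof}

\subsection{Short solutions}

Call a solution of a triangular system \emph{shortest} if it minimizes $\sum_x|h(x)|$ in its equivalence class. The next lemma adapts the classical bound on the exponent of periodicity (see \cite{KP}).

\begin{lemma}\label{lem:period}
There is a moderate $E$ with the following property. For a shortest solution of a system of height $N$, every segment with period $d$ has length at most $E\max(d,N)$.
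\end{lemma}
\begin{proof}
Fix a cyclically reduced word $u$ that is not a proper power. The cuts divide the rows into $O(n)$ \emph{items}. A \emph{block} of a word is an occurrence of $u^{\pm e}$, with $e\ge2$, that cannot be extended by another copy of $u^{\pm1}$. Two blocks of one word overlap in fewer than $|u|$ letters. It is enough to show that the largest exponent $e_0$ of a block of an item is at most $M\theta_0$, where $\theta_0=\max(1,N/|u|)$.

Given integers $t(e)$, replace each block $u^{\pm e}$ of each item by $u^{\pm(e-t(e))}$. A band is respected if, for each block of its word, the sum of $t(e)$ over the item blocks inside it is the same in both bases. This condition is vacuous unless the block contains a cut in its interior, in one of the two bases. So we get $O(n^2)$ homogeneous linear equations, each with $O(n)$ terms. The assignment $t(e)=e$ satisfies them up to $O(n)$.

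Let $\mathcal E$ consist of $e_0$ and the exponents in these equations, and let $K$ be a large moderate number. If $e_0>K^{|\mathcal E|+2}\theta_0$, there is $\theta\ge\theta_0$ such that $\mathcal E$ misses $(\theta,K\theta]$ and $e_0>K\theta$. Put $t(e)=0$ unless $e\in\mathcal E$ and $e>\theta$. On the remaining exponents, $t(e)=e$ satisfies the equations up to $O(n\theta)$. If $K$ is large enough, Lemma \ref{lem:la}(i) gives an exact integer solution with $|t(e)-e|<K\theta/4$ on these exponents.

The constant rows are untouched. The multiples of $t$ give a connected family of relabellings, and $t$ itself shortens $h$. This is a contradiction.
\end{proof}

The published bounds on shortest solutions of general systems that we know are doubly exponential (see \cite{Jez}). We need a singly exponential one, valid in each component. Its proof is a quantitative form of the independent generators argument from the theory of systems of isometries \cite{GLP,Gab}.

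\begin{proposition}\label{prop:short}
Every solution of a system of size at most $n$ and height $N$ is equivalent to one with $|h(x)|\le MN$ for all $x$.
\end{proposition}
\begin{proof}
If $N=0$, composing with the endomorphisms of $F$ gives a connected family that contains the trivial solution. So let $N\ge1$, let $S$ be triangular and let $h$ be shortest. Let $K>E+1$ be a moderate integer, to be chosen at the end. The numbers $M$ below do not depend on $K$.

Number the ends of the bands. A move \emph{touches} an end if it uses that band and the moved segment reaches that end. Let $\tau_j$ be the largest $w$ such that the two segments of length $w$ at the end $j$, one in each base, are joined by a chain touching no end $i\ge j$. Put $\tau_j=0$ if there is no such $w$. By restriction, such a chain exists for every $w\le\tau_j$.

Suppose that some row is longer than $K^{Cn}N$, for a large absolute constant $C$. Then we can find an integer $\varepsilon\ge N$ such that, with $k=K\varepsilon$,
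\begin{itemize}
\item no row length, band length or $\tau_j$ lies in $(\varepsilon,Kk]$, and
\item some row is longer than $Kk$.
\end{itemize}
Call rows and bands \emph{short} or \emph{long} accordingly. An end $j$ of a long band is \emph{essential} if $\tau_j\le\varepsilon$. The \emph{margin} of a letter in a long base is the number of letters between it and the nearer end. Moves of letters with margin at least $k$ generate an equivalence relation on letters. We call its classes \emph{$k$-classes}.

\smallskip\noindent\emph{Step 1: the essential ends give a forest.}
Form a graph on the $k$-classes as follows. For each essential $j$ and each $\varepsilon\le\kappa<k$, an edge $(j,\kappa)$ joins the two letters of margin $\kappa$ at $j$. Suppose there is a cycle. Choose an edge $(j,\kappa)$ in it with $\kappa$ least, and then with $j$ greatest. The rest of the cycle carries the whole segment of length $2\kappa+1$ centred at the letter, and touches only ends $i<j$. Hence $\tau_j\ge2\kappa+1>\varepsilon$, which is false. So the graph is a forest.

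\smallskip\noindent\emph{Step 2: the other ends are redundant.}
Consider assignments of elements of $F$ to letters that are constant on $k$-classes. Let $R(i,\mu)$ say that the letters with margin in $[\mu,k)$ at the end $i$ have the same product in both bases. This is vacuous for $\mu\ge k$. A long band is respected if $R(j,0)$ holds at both of its ends.

If $j$ is not essential, fix a chain as in the definition of $\tau_j$, with $w=Kk$. At each move of this chain, let $i$ be the end of the base on the side corresponding to $j$, and let $d$ be its distance from the moved segment. If $d<k$, draw an arrow $j\to i$ of weight $d$. Note that $d=0$ forces $i<j$.

Follow the letters of margin in $[\mu,k)$ at $j$ along the chain. They stay at least $k$ away from the opposite ends of the bases. So $R(j,\mu)$ follows from the relations $R(i,\mu+d)$, taken over the arrows leaving $j$. This recursion terminates. Thus $R(j,0)$ follows from the $R(i,\mu)$ in which $i$ is essential and $\mu<k$ is the weight of a directed path from $j$ to $i$.

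For such a path, the word of length $Kk-k$ read inward from $j$ is also read inward from $i$, starting at margin $\mu$. Two values of $\mu$ for the same pair $(j,i)$ would give a segment of length $Kk-k>Ek$ with period less than $k$, against Lemma \ref{lem:period}. Therefore $O(n^2)$ relations $R(i,\mu)$, with $i$ essential, ensure that all long bands are respected.

\smallskip\noindent\emph{Step 3: a small system.}
\emph{Freeze}, at its original value, every $k$-class that meets a short row, meets a short base, or contains a letter of margin less than $\varepsilon$. There are $O(n\varepsilon)$ such classes. This takes care of the constant rows and the short bands, and it lets us replace each $\mu<\varepsilon$ by $\varepsilon$. At each essential end, cut the range $[\varepsilon,k)$ at the values $\mu$ from Step 2. For each resulting interval, impose the equation saying that the products in the two bases agree. These $O(n^2)$ equations imply the relations of Step 2, and they use disjoint sets of edges of the forest.

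Choose the cuts, and the points of long bases at the distances $\varepsilon$, $\mu$ and $k$ from their ends. These are $O(n^2)$ points. Call \emph{marks} their images under chains that move points only at distance at least $k$ from both ends of a base. The marks cut the rows into \emph{tiles}, and moves of margin at least $k$ carry tiles to tiles. Following an endpoint back to a chosen point shows that each class of tiles has a member adjacent to a chosen point. So there are $O(n^2)$ classes of tiles.

Distinct marks coming from one chosen point have neighbourhoods of radius $k$ that spell the same word, up to inversion. If two of them have the same orientation and are at distance $d\le k$ in a row, then a segment of length $2k$ has period $d$. Lemma \ref{lem:period} gives $d\ge2k/E$. Hence a segment of length $\ell\ge k$ meets at most $M\ell/k$ tiles.

Take one unknown for each unfrozen class of tiles. Our equations become a system $T$ of $O(n^2)$ equations, each involving at most $M$ tiles. Each solution of $T$ gives a relabelling.

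\smallskip\noindent\emph{Step 4: shortening.}
While some unknown occurs exactly once in $T$, remove the equation that contains it, and use that equation to define it. Let $\occ(t)$ be the number of occurrences of a class of tiles $t$ in the equations that remain, and let $|t|$ be its original length. A forest has no more edges than vertices, so
\[\tfrac12\sum_t\occ(t)|t|\le\sum_{\occ(t)>0}|t| .\]
The classes with $\occ(t)=1$ are frozen. It follows that
\[\sum_{\occ(t)\ge3}\occ(t)|t|\le3\sum_{\occ(t)=1}|t|=O(n\varepsilon).\]
Freeze the classes with $\occ(t)\ge3$ as well. What remains is a quadratic system of size $O(n^2)$ and height $O(n\varepsilon)$.

Apply Lemma \ref{lem:quad} to it, send the unconstrained unknowns to $1$, and solve the removed equations in reverse order. We obtain an equivalent solution of $T$ in which every tile has length at most $M\varepsilon$. Short rows are unchanged. A long row of length $\ell$ now has length at most $M\varepsilon\ell/k=M\ell/K$. For $K>M$ this contradicts the choice of $h$.
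\end{proof}

\subsection{Anchoring to the coefficients}

From now on $S$ is triangular and $h$ is isolated. Let $A$ be a set of letters that contains the constant rows, and let $U$ be its complement.

\begin{definition}
A \emph{gap} is a maximal segment of $U$. A \emph{leak} is a maximal segment of a base that lies in $U$ and is carried into $A$ by that band. It is an \emph{end leak} if it reaches an end of the base. Otherwise it is an \emph{island} if both adjacent letters are in $U$, and a \emph{drift} if they are not.
\end{definition}

\begin{lemma}\label{lem:leak}
Suppose that there are $c$ gaps and no islands. Let $\eta_0$ and $\eta_1$ be the greatest lengths of an end leak and of a drift, each taken to be $0$ if there is none. Then $|U|\le Mc(\eta_0+c\eta_1)$, where $M$ does not depend on $c$.
\end{lemma}
\begin{proof}
Divide the gaps at the cuts, and take one unknown for each of the $c+O(n)$ fragments. Let $g$ be the intersection of a gap with a base. As there are no islands, the image of $g$ meets at most one such intersection $g'$ in the other base. If it meets none, then $g$ is a leak, and we require its product to keep its value. Otherwise $g=\alpha X\beta$ and $g'=\alpha'X\beta'$, where $X$ is the overlap and $\alpha,\beta,\alpha',\beta'$ are leaks or empty. We then impose
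\[\alpha^{-1}g\beta^{-1}=\alpha'^{-1}g'\beta'^{-1},\]
with the leaks as coefficients. Every solution of these equations gives a relabelling that is unchanged on $A$.

Only $O(n)$ gaps contain or touch a cut. They enter $O(n^2)$ equations, each of size $O(n)$. All other equations have the form $X=\gamma$ or $X=\alpha Y^{\pm1}\beta$, with coefficients of length at most $2\eta_1$. Eliminate unknowns along a spanning forest of the graph formed by these other equations. Each of them that is left then has one unknown, and by Lemma \ref{lem:one} we keep at most two for each unknown.

The system is now a disjoint union of systems of size $n^{O(1)}$ and height $O(\eta_0+c\eta_1)$. By Proposition \ref{prop:short}, the original solution is equivalent to one in which every fragment has length at most $M(\eta_0+c\eta_1)$. By \eqref{eq:const} the values of the rows do not change. The original rows were reduced, so the new fragments have total length at least $|U|$.
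\end{proof}

\begin{proposition}\label{prop:anchor}
There is a moderate $L$ such that, for every isolated solution, each letter is carried into a constant row by a chain of at most $L$ moves.
\end{proposition}
\begin{proof}
Start with $A$ equal to the constant rows, and add one leak at each step. Add an island if there is one. If not, add a longest end leak when $\eta_0\ge c\eta_1$, and a longest drift otherwise. By Lemma \ref{lem:leak} there is a leak as long as $U\neq\emptyset$. It is enough to show that the number $s$ of steps is moderate.

Each end step puts a new end letter of a base into $A$, so there are $O(n)$ end steps. End steps and island steps increase $c$ by at most one. A drift step extends a component of $A$, and does not increase $c$.

An island is the image of a whole component of $A$ in a nonconstant row. By induction, all such components have length at least $\rho$, the length of the shortest end leak added so far. When that leak was added we had $|U|\le Mc_*\rho$, where $c_*$ is the largest value of $c$ at the end steps so far. So at most $Mc_*$ island steps occur before the next end step. It follows that $c$ and the number of island steps never exceed $M^{O(n)}$, which is moderate.

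At a drift step we have $|U|\le Mc^2\eta_1$. So the step multiplies $|U|$ by at most $1-1/M$. On the other hand, the endpoints of gaps are always images of cuts under at most $s$ moves. Thus each value of $|U|$ is the value at $\xi(h)$ of a form of norm at most $Ms$. By Lemma \ref{lem:la}(ii), the nonzero values lie in $m$ intervals of ratio $(Ms)^{O(m)}$. Therefore $s\le M\log(2s)$, and $s$ is moderate.
\end{proof}

\subsection{Comparing two solutions}

Let $H$ be a sufficiently large constant multiple of $L$. Sort the isolated solutions by the signs ($+$, $-$ or $0$) that the forms of norm at most $H$ take at $\xi(h)$. Call the resulting sets \emph{chambers}. They correspond to faces of an arrangement of at most $(2H+1)^m$ hyperplanes in $\R^m$, so their number is moderate.

Divide the rows into \emph{pieces} at all images of cuts under at most $L$ moves. A chain of at most $L$ moves that applies to one letter of a piece applies to the whole piece. For each piece choose such a chain into a constant row, taking the empty chain for the pieces of constant rows.

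For each band, take the common refinement of the divisions of its two bases. Each part of this refinement is carried into the constant rows in two ways, once from each base. This gives a \emph{repeat}: two oriented segments $[a,b]$ and $[c,d]$ of constant rows that spell the same word $q$.

Every step of this construction is decided by signs of forms of norm $O(L)$. So we can make the same choices throughout a chamber. We then regard the endpoints $a$ of the transported pieces and of the repeats as forms $a(\xi)$ of norm at most $H$. The lengths of the repeats are such forms too. The numbers of pieces, repeats and endpoints are moderate.

Let $y_a$ be the prefix of its constant row that ends at $a$. These elements solve the system $Y$ made of the equations
\begin{equation}\label{eq:rep}
y_a^{-1}y_b=y_c^{-1}y_d,
\end{equation}
one for each repeat, together with the equations that fix $y_a$ at the ends of the constant rows. Given any solution of $Y$, give the value $y_a^{-1}y_b$ to a piece that is carried to $[a,b]$. The products telescope, so bands and constant rows are respected. We obtain a word map $\pi:V(Y)\to V(S)$. For each $h$ in the chamber, it takes the corresponding $y$ to $h$. In particular $\xi(h)$ determines $h$ within its chamber.

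\begin{definition}
The \emph{offset} of a repeat is the form $\pm a\mp c$, where $a$ and $c$ are each measured in the direction of their own segment and the second is subtracted from the first. The \emph{weight} $\wt(q)$ of a word is the least $\lambda$ such that $q=\alpha v\beta$ without cancellation, where $|\alpha|,|\beta|\le\lambda$ and $v$ has a period at most $\lambda$.
\end{definition}

For $h,h'$ in one chamber at distance $\delta$, we mark the objects that belong to $h'$ with a prime and put $z_a=y_a^{-1}y'_a$. Then $|z_a|=|a(\xi')-a(\xi)|\le H\delta$.

\begin{lemma}\label{lem:shift}
Consider a repeat with $|q|>50H\delta$.
\begin{itemize}
\item[(i)] If its offset is the same for $h$ and $h'$, then $z_a=z_c$ and $z_b=z_d$.
\item[(ii)] Otherwise $\wt(q)\le2H\delta$. If $q=\alpha v\beta$ realizes the weight and $u$ is the shortest period of $v$, taken as a prefix, then $z_cz_a^{-1}$ is a power of $\alpha u\alpha^{-1}$.
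\end{itemize}
\end{lemma}
\begin{proof}
Let $\sigma$ be the change of offset, so that $|\sigma|\le2H\delta$. Let $q_i$ be the prefix of $q$ of length $i$. For $2H\delta\le i\le|q|-2H\delta$, the repeat of $h'$ matches the point at distance $i$ from $a(\xi)$ with the point at distance $i-\sigma$ from $c(\xi)$. Hence $z_cz_a^{-1}=q_{i-\sigma}q_i^{-1}$. Together with \eqref{eq:rep} this gives (i). If $\sigma\ne0$, this middle part of $q$ has period $|\sigma|$, which bounds the weight. By the Fine--Wilf theorem $|u|$ divides $\sigma$, and (ii) follows.
\end{proof}

The first gap principle says that a solution sees the others at few scales.

\begin{proposition}\label{prop:gap1}
Fix $h$. As $h'\ne h$ ranges over its chamber, $\lfloor\log_2\delta\rfloor$ takes a moderate number of values.
\end{proposition}
\begin{proof}
List the lengths of the pieces of $h$, and the lengths and weights of its repeats. Given $h'$, let $\lambda$ be the largest listed number not exceeding $50H\delta$, or $0$ if there is none. There are moderately many possibilities for $\lambda$.

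In terms of $z$, equation \eqref{eq:rep} reads $z_cz_a^{-1}q=qz_dz_b^{-1}$. Keep it if $|q|\le50H\delta$. In case (i) of Lemma \ref{lem:shift}, replace it by $z_a=z_c$ and $z_b=z_d$. In case (ii), write $q=(\alpha u\alpha^{-1})^eq_*$ with $|q_*|\le3\lambda$, and replace it by
\[[z_cz_a^{-1},\alpha u\alpha^{-1}]=1,\qquad z_cz_a^{-1}q_*=q_*z_dz_b^{-1}.\]
Add $z_a=1$ at the ends of the constant rows. The new equations hold for $z$, and they imply the old ones. They form a system of moderate size and height $O(\lambda)$.

Apply Proposition \ref{prop:short} to this system, and then \eqref{eq:const} to $h'$. For each unknown $x$ we get
\[h'(x)=w_0P_1w_1\cdots P_rw_r,\qquad|w_i|\le\Lambda:=2^M\lambda,\]
where $P_1,\ldots,P_r$ are the pieces of $h(x)$ longer than $50H\delta$. The other pieces have been absorbed in the $w_i$.

Let $M_1$ be a large moderate number. If $\delta\le M_1\Lambda$, then $\lambda/(50H)\le\delta\le M_12^M\lambda$. This leaves moderately many values of $\lfloor\log_2\delta\rfloor$.

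Suppose instead that $\delta>M_1\Lambda$, and choose $x$ attaining the maximum in \eqref{eq:dist}. Put $c_i=(P_i^{-1}|w_iP_{i+1})$. Since $|h'(x)|\le|h(x)|-2c_i+M\Lambda$, we have $c_i\le\delta$. So the cancellations at different junctions do not meet, and
\[\Bigl|\,|h(x)|-|h'(x)|-2\sum_i c_i\Bigr|\le M\Lambda .\]
If $M_1$ is large enough, some $c_i$ lies in $[\delta/M,\delta]$ and exceeds $20\Lambda$. By Lemma \ref{lem:cancel}, this $c_i$ has $O(1)$ possible dyadic sizes once $\lambda$, $P_i$ and $P_{i+1}$ are given. Again moderately many values remain.
\end{proof}

The second says that two solutions can separate only at a scale where something happens to one of them.

\begin{proposition}\label{prop:gap2}
Let $h,h'$ lie in one chamber at distance $\delta$, and let $\lambda>0$. Suppose that each repeat is of one of these kinds:
\begin{itemize}
\item[(I)] $|q|,|q'|\le\lambda$;
\item[(II)] $|q|,|q'|>50H\delta$, and the offset is the same for $h$ and $h'$;
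\item[(III)] $|q|,|q'|>50H\delta$, and $\wt(q),\wt(q')\le\lambda$.
\end{itemize}
Then $\delta\le M\lambda$.
\end{proposition}
\begin{proof}
Assume that $\lambda\le\delta$. We will deform $y'$ inside $V(Y)$ until it is within $M\lambda$ of $y$.

In a repeat of kind (III), the periodic parts of the segment $[a,b]$ for $h$ and for $h'$ have a long overlap. So they lie on the axis of one element $g$, not a proper power, which translates from $a$ towards $b$ by at most $\lambda$. The vertices $y_a,y_b,y'_a,y'_b$ are within $\lambda$ of this axis. The segment $[c,d]$ likewise gives an element $\hat g$, and $y_a'^{-1}gy'_a=y_c'^{-1}\hat gy'_c$.

Consider the following equations. They have height $O(\lambda)$, and they hold for $z$:
\begin{itemize}
\item $z_a=1$ at the ends of the constant rows;
\item $z_a^{-1}qz_b=q'$ and $z_c^{-1}qz_d=q'$ for kind (I);
\item $z_a=z_c$ and $z_b=z_d$ for kind (II);
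\item $z_a^{-1}(y_a^{-1}gy_a)z_a=y_a'^{-1}gy'_a$ for kind (III), and likewise at $b,c,d$.
\end{itemize}
Join two endpoints by an edge if they share an equation. In each component of this graph, eliminate all unknowns but one along a spanning tree and apply Lemma \ref{lem:one}. For some $\lambda_1\le M\lambda$, each component is of one of three types.

\emph{The unknown is free.} Then no endpoint of the component belongs to a repeat of kind (III). Deform the unknown to $1$. This keeps us in $V(Y)$ and gives $|z_a|\le\lambda_1$ on the component.

\emph{The unknown is determined.} Then $|z_a|\le\lambda_1$ already, by Proposition \ref{prop:short} applied to two equations.

\emph{The unknown ranges over a coset.} Then the solutions replace each $y'_a$ by $g_a^{j_a}y'_a$, with $j_a\in\Z$ constant on the component. The $g_a$ are conjugate to each other and are not proper powers. A nontrivial power of $g_a$ moves both $y_a$ and $y'_a$ by at most $\lambda_1$. So $g_a$ has translation length $\ell\le\lambda_1$, and its axis passes within $\lambda_1$ of both vertices. At an endpoint of a repeat of kind (III), $g_a$ is the corresponding $g^{\pm1}$ or $\hat g^{\pm1}$.

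Put $j_a=0$ on the determined components. For kinds (I) and (II), equation \eqref{eq:rep} holds for every choice of $j$. For kind (III), count the exponents with respect to $g$ and $\hat g$. Then \eqref{eq:rep} holds as soon as
\begin{equation}\label{eq:lin}
j_b-j_a=j_d-j_c .
\end{equation}
This involves only one conjugacy class of elements $g_a^{\pm1}$, so we treat one class at a time.

Let $s_a$ be the signed distance along the axis of $g_a$ from the projection of $y_a$ to that of $y'_a$. Up to an error $O(\lambda_1)$, the numbers $s_a$ satisfy the same linear conditions as the $j_a$. They agree along edges, because the distance from $y_a$ to $g_a^jy'_a$ is $|s_a+j\ell|+O(\lambda_1)$ for all $j$, and this distance changes by at most $2\lambda$ along an edge. They satisfy \eqref{eq:lin}, because both sides are $|q'|-|q|+O(\lambda_1)$.

Moreover $s_a=f_a(\xi'-\xi)+O(\lambda_1)$, where $f_a$ is one of the forms $\pm a$. Substitute the forms $f_a$ in the linear conditions, and apply Lemma \ref{lem:la}(i) to $(\xi'-\xi)/\ell\in\R^m$. We get $v\in\Z^m$ such that $j_a=-f_a(v)$ satisfies the conditions exactly, and $|s_a+j_a\ell|\le M\lambda$. The multiples of $j$ form a connected family in $V(Y)$, and $g_a^{j_a}y'_a$ is within $M\lambda$ of $y_a$.

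So $y'$ is equivalent to a solution within $M\lambda$ of $y$. By \eqref{eq:const}, $|h'(x)|\le|h(x)|+M\lambda$ for all $x$. The hypotheses are symmetric in $h$ and $h'$, so \eqref{eq:dist} finishes the proof.
\end{proof}

\subsection{The number of isolated points of $V(S)$}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. A system of equations over $F$ in which the unknowns occur at most $n$ times, $n\geq 2$, has at most $2^{n^C}$ isolated solutions. In particular, if it has more than $2^{n^C}$ solutions, then it has infinitely many.
\end{theorem}
\begin{proof}
It is enough to bound the number of solutions in one chamber. Choose a moderate $Q>50H$ that exceeds twice the constant of Proposition \ref{prop:gap2}. A power of two $\Delta\ge1$ is \emph{critical} for $h$ if some repeat of $h$ has length in $[\Delta/Q,Q\Delta]$. By Lemma \ref{lem:la}(ii), each $h$ has $n^{O(1)}$ critical numbers.

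Let $X$ be a subset of the chamber with at least two elements. It is finite, because the topology is Noetherian. Its \emph{scale} is the least power of two that is at least its diameter. Say that $X$ has \emph{complexity at most} $(d,k)$ if
\begin{itemize}
\item the affine span of $\xi(X)$ has dimension at most $d$, and
\item each $h\in X$ has at most $k$ critical numbers not exceeding the scale of $X$.
\end{itemize}
We claim that such an $X$ is a union of $M$ sets, each of which is a singleton or has complexity at most $(d-1,k)$ or $(d,k-1)$. The chamber has $d+k=n^{O(1)}$, so the claim bounds its cardinality by $M^{n^{O(1)}}$, as required.

Let $\Delta$ be the scale of $X$. We divide $X$ into three parts.

The first part consists of those $h$ for which $\Delta$ is critical. Cover their vectors $\xi(h)$ by $2^m$ cubes of side $\Delta/2$. In each cube $k$ has dropped.

The second part consists of the remaining $h$ that have a repeat of weight greater than $\Delta/Q$ whose offset is not constant on $X$. Sort them by the choice of this repeat, and then by cubes of side $\Delta/(50HQ)$. This gives moderately many sets. On each of them that offset is constant, by Lemma \ref{lem:shift}(ii) and the inequality $|q|\geq\wt(q)$. So $d$ has dropped.

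Let $X_1$ be the rest, and take $h,h'\in X_1$. The two lengths of a repeat differ by at most $H\Delta$. So they are both less than $\Delta/Q$ or both greater than $Q\Delta$. If the offsets differ, both weights are at most $\Delta/Q$. Proposition \ref{prop:gap2} applies with $\lambda=\Delta/Q$, and it shows that $X_1$ has diameter at most $\Delta/2$.

Repeat the division with $X_1$. We obtain sets $X=X_0\supset X_1\supset\cdots\supset X_r$ with strictly decreasing scales $\Delta_i$, where $X_{r+1}$ has at most one element. Fix $h\in X_r$. Each $X_i$ has a member whose distance from $h$ lies in $(\Delta_i/4,\Delta_i]$. By Proposition \ref{prop:gap1}, $r$ is moderate. This proves the claim.
\end{proof}

No subexponential bound is possible. A two-element subset of $F$ is closed, so it is defined by a finite system. Taking $r$ copies of that system in distinct unknowns gives size $O(r)$ and exactly $2^r$ solutions.

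Finally, consider a rigid limit group with relations $S(x,p)$, in the sense of \cite{Sel1}, and fix a value of the parameters $p$. Suppose that a solution lies in an infinite irreducible subvariety. A sequence of solutions that discriminates the coordinate group of this subvariety has $p$ fixed and $x$ unbounded. So it has a flexible subsequence, and the given solution factors through a flexible quotient. Rigid solutions are therefore isolated. It follows that Sela's bound \cite{Sel3} on their number can be taken to be $2^{n^C}$, where $n$ counts only the occurrences of $x$.

Theorem \ref{thm:main} does not count infinite families, such as Sela's strictly solid families or the orbits described in \cite{Tou}. We do not know whether the same bound holds for the number of all connected components of $V(S)$.

\section{A Cautionary Example}

Theorem \ref{thm:main} gives an elementary bound for one of the inputs to the work on Tarski's problem. One might hope for elementary bounds for the whole first order theory of $F$, whose decidability is the subject of \cite{KM}. A single equation in two unknowns rules this out. The argument only combines two known theorems, but we have not seen its conclusion recorded.

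\begin{theorem}\label{thm:tower}
There is a word $w$ in four letters such that, for all noncommuting $a,b\in F$ and all $u\in F$, the equation
\[w(a,b,x,y)=u\]
has at most one solution. Consequently, the first order theory of $F$, in the language of groups without constants, cannot be decided in time bounded by any fixed tower of exponentials.
\end{theorem}
\begin{proof}
Lee \cite{Lee}, refining a construction of Ivanov \cite{Iva}, gives a word $w$ in four letters with two properties. First, $w$ vanishes on a tuple in $F$ if and only if the tuple generates a cyclic group. Second, two tuples on which $w$ takes the same nontrivial value are simultaneously conjugate.

Suppose that $w(a,b,x,y)=w(a,b,x',y')$, where $a$ and $b$ do not commute. This value is nontrivial, so the two tuples are conjugate. The conjugator centralizes $a$ and $b$, so it is trivial. Thus $\rho_{a,b}(x,y)=w(a,b,x,y)$ is an injection $F\times F\to F$.

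Ferrante and Rackoff \cite[Chapter 8]{FR} prove that the first order theory of any nonempty class of injections $\rho:\mathbb N\times\mathbb N\to\mathbb N$ is not elementary recursive. Let $\varphi$ be a sentence about $\rho$, and obtain $\varphi^*$ by replacing each atomic formula $\rho(x,y)=z$ by $w(a,b,x,y)=z$. Then $\varphi$ holds for all the $\rho_{a,b}$ if and only if
\[F\models\forall a\,\forall b\,\bigl([a,b]\ne1\to\varphi^*\bigr).\]
Since $F$ is countable and this translation takes polynomial time, the result follows.
\end{proof}

\end{document}
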